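\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{rrule}{Reduction Rule}

\newcommand{\MC}{\textsc{Maximum Clique}}
\newcommand{\PDC}{\textsc{Pseudo-Disk Clique}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cP}{\mathcal P}
\newcommand{\defproblem}[3]{\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
#1\\ {\bf Input:} #2\\ {\bf Task:} #3\end{minipage}}\medskip}

\title{{\sc Maximum Clique} in Pseudo-Disk Graphs\\ in Randomized Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
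We study \MC\ in intersection graphs of pseudo-disks, that is, Jordan regions whose boundaries pairwise cross at most twice. Approximation schemes are known for Euclidean disks and for homothets of a centrally symmetric convex set, and it has been asked whether one exists for convex pseudo-disks. We show that the problem can be solved exactly in randomized polynomial time for all pseudo-disks, convex or not, when their arrangement is given. On the geometric side, we turn the regions into a system of implications of polynomial size, drawn on a sphere in such a way that of any two literals at the same point, one implies the other. On the algorithmic side, we show how to delete vertices so that, with constant probability, an optimal solution survives and its distance from the linear programming bound shrinks by a constant factor. A logarithmic number of such steps solves the problem.
\end{abstract}

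\section{Introduction}

The intersection graph of a family of sets has a vertex for each set and an edge for each intersecting pair. In such a graph, \MC\ asks for a largest subfamily of pairwise intersecting sets. Already in the plane, the complexity of this problem depends strongly on the shapes. It is polynomial for unit disks~\cite{CCJ90}, and it is APX-hard for ellipses and for triangles~\cite{AW05,B21}. Two ellipses or two triangles can cross, so that each cuts the other into two pieces. Two disks cannot. In this paper we show that forbidding such crossings is enough to make the problem tractable.

\subsection{Problem Studied and Context}

A finite family of closed Jordan regions in the plane is a family of \emph{pseudo-disks} if the boundaries of any two members are disjoint or meet in exactly two points, at which they cross.

\defproblem{\PDC}{A family of $n$ pseudo-disks, given by the plane map formed by their boundaries.}{Find a largest subfamily of pairwise intersecting pseudo-disks.}

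\noindent
Clark, Colbourn and Johnson~\cite{CCJ90} solved the case of unit disks in 1990. For disks of arbitrary radii, Bonamy et al.~\cite{B21} proved that any two vertex-disjoint odd cycles in the complement of the intersection graph are joined by an edge. From this they derived a randomized efficient polynomial time approximation scheme (EPTAS) and an exact algorithm with running time $2^{\tilde O(n^{2/3})}$. Keil and Mondal~\cite{KM25} gave an algorithm with running time $n^{2t+O(1)}$ for disks with $t$ different radii. See Gao et al.~\cite{G26} for faster approximations and for a recent account of the problem.

Less is known for other shapes. Homothets of a fixed convex polygon have polynomially many maximal cliques, with an exponent that depends on the polygon~\cite{Br18}. Bonnet, Grelier and Miltzow~\cite{BGM20} extended the algorithm for unit disks to translates of a convex set, and the EPTAS to homothets of a centrally symmetric convex set. They left open whether there is an EPTAS for convex pseudo-disks. Grelier~\cite{Gr22} obtained partial results on this question.

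\subsection{Our Contributions}

Our main result is an exact algorithm, and it does not need convexity.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm for \PDC. It always returns a clique, and this clique is maximum with probability at least $1-2^{-n}$.
\end{theorem}

Thus the problem is not NP-hard unless $\mathrm{NP}=\mathrm{RP}$. We work throughout with independent sets in the \emph{disjointness graph}, in which two regions are adjacent if they do not intersect. All that we need from the geometry is contained in the following definition. One may think of $h_u(i)$ as the support function of a convex set $u$ in the $i$th of $2N$ directions, where directions $i$ and $i+N$ are opposite.

\begin{definition}
A \emph{support model} of a graph $G=(V,E)$ consists of rational numbers $h_u(i)$, for $u\in V$ and $i\in\mathbb Z_{2N}$, with the following properties.
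\begin{enumerate}[(S1)]
\item For all $u,v\in V$, possibly equal, $uv\in E$ if and only if $h_u(i)+h_v(i+N)<0$ for some $i$.
\item There are no $u,v\in V$ and cyclically ordered indices $i_1,i_2,i_3,i_4$ such that $h_u-h_v$ is positive at $i_1,i_3$ and negative at $i_2,i_4$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:model}
There is a randomized polynomial time algorithm that, given a support model of an $n$-vertex graph, returns an independent set that is maximum with probability at least $1-2^{-n}$.
\end{theorem}

Theorem~\ref{thm:model} also applies directly to homothets of any compact convex set, provided that separating directions and support values can be computed (Section~\ref{sec:model}).

\subsection{Our methods and an overview of the algorithm}

We first replace the regions by a support model. We then repeatedly re-sort the orders given by the model, using triangle flips in one direction only, as in the theory of pseudoline arrangements~\cite{FW01}. The record of this process is a skew-symmetric network of implications drawn on the sphere. Negation corresponds to the antipodal map, and the literals above any one point form a chain. Independent sets correspond to truth assignments, and the gap $k$ between the linear programming bound and the optimum becomes the capacity of a cut. Measuring progress by this gap, and expressing it by skew-symmetric cuts, are known techniques from parameterized algorithms for \textsc{Vertex Cover} and \textsc{Almost 2-SAT}~\cite{LNRRS14,RS17}. A related count of slack edges is used by Conforti et al.~\cite{CFHW} for graphs in the projective plane.

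Next we pack $\Omega(k)$ closed walks, each passing through a literal and its negation. Any two of them, taken together with their antipodal copies, meet on the sphere. The same topological fact underlies the treatment of unit balls in~\cite{B21}. An optimal assignment changes its value only a constant number of times on an average walk, so we can guess its value on a random short piece. If the guess has many consequences, we have made progress.

The difficult case is the one in which guesses have few consequences. There we extract a large grid from the walks, by an argument in the spirit of the work of Fox and Pach on dense string graphs~\cite{FP12}. We compare the optimal assignment with a reference set obtained from a minimum cut. The region where the assignment exceeds the reference is disjoint from its antipode, so the two cannot cross each other in the grid. This confines some components of their difference to a strip, which we guess among constantly many. Inside the strip, one more minimum cut finds many literals that are certainly false. We delete the vertices that imply them.

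\section{Preliminaries}

Let $G=(V,E)$ be a graph with $n$ vertices and independence number $\alpha(G)$. We write $\LP(G)$ for the maximum of $\sum_v y_v$ over all $y\in[0,1]^V$ with $y_u+y_v\le1$ for $uv\in E$. The \emph{deficiency} of $G$ is $\df(G)=2\LP(G)-2\alpha(G)$.

\begin{prop}[\cite{NT75}]\label{prop:nt}
An optimal solution $y\in\{0,\frac12,1\}^V$ can be found in polynomial time. If $V_a=\{v:y_v=a\}$, then $\alpha(G)=|V_1|+\alpha(G[V_{1/2}])$ and $\LP(G[V_{1/2}])=|V_{1/2}|/2$.
\end{prop}

In particular, the deficiency is an integer between $0$ and $n$, and the following rule preserves it.

\begin{rrule}\label{rule:nt}
Add $V_1$ to the solution and replace $G$ by $G[V_{1/2}]$.
\end{rrule}

We call $G$ \emph{reduced} if $\LP(G)=n/2$. By duality, a reduced graph has a \emph{fractional perfect matching}: numbers $c_{uv}\ge0$ on the edges that sum to $1$ at every vertex.

\medskip\noindent{\bf Skew-symmetric networks.}
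Let $L$ be a finite set of \emph{literals} with an involution $z\mapsto\bar z$ that has no fixed point. The \emph{mirror} of an arc $z\to z'$ is $\bar z'\to\bar z$. The mirror of a set or a walk $S$ is denoted by $\bar S$, and we often identify a walk with its set of literals. A directed multigraph on $L$ with capacities in $(0,\infty]$ is \emph{skew-symmetric} if taking mirrors preserves arcs and capacities. We write $e(A,B)$ for the total capacity of the arcs from $A$ to $B$, and $\partial A=e(A,L\setminus A)$. The set $A^*=L\setminus\bar A$ satisfies $\partial A^*=\partial A$. We write $z\preceq z'$, and say that $z$ \emph{implies} $z'$, if there is a possibly trivial path of infinite arcs from $z$ to $z'$. An \emph{assignment} is a set that contains exactly one of $z,\bar z$ for every $z$.

\begin{prop}[\cite{APT79}]\label{prop:2sat}
If no closed walk of a skew-symmetric digraph contains a literal and its negation, then there is an assignment that no arc leaves. It can be found in polynomial time.
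\end{prop}

In a weighted family, a \emph{random} member is always chosen with probability proportional to its weight. The weight of an ordered pair is the product of the two weights.

\section{From pseudo-disks to support models}\label{sec:model}

We start with two cases in which straight lines suffice. For convex sets, take a strictly separating direction for every disjoint pair, add the opposite directions, and let $\theta_0,\dots,\theta_{2N-1}$ be the resulting unit vectors in cyclic order. The numbers $h_u(i)=\max_{x\in D_u}\langle x,\theta_i\rangle$ satisfy (S1). If $D_u=x_u+r_uK$ and $r_u\ge r_v$, then $h_u-h_v$ is the support function of $x_u-x_v+(r_u-r_v)K$. The directions in which it is negative form an arc, which gives (S2). For convex pseudo-disks, the proof of Lemma~\ref{lem:model} below works with Euclidean lines and with the orders given by projections in generic directions.

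For general pseudo-disks we have to construct the lines. We use the extension theorem of Snoeyink and Hershberger, which is needed only here.

\begin{prop}[\cite{SH91}]\label{prop:sh}
Let $\Gamma$ be a finite family of Jordan curves, any two of which are disjoint or meet in exactly two points, at which they cross. For any three points that do not lie on a common curve of $\Gamma$, a Jordan curve through these points can be added to $\Gamma$ so that this property is preserved.
\end{prop}

The curve is constructed by sweeping the arrangement with local moves, which takes polynomial time.

A \emph{generalized configuration} in general position is a finite set $\cP$ with a pseudoline through every two of its points and through no third, such that any two of these lines cross exactly once. Segments and triangles are defined by means of these lines. If there are $N$ lines, then there are $2N$ unbounded faces in a cyclic order. Put $p<_iq$ if the $i$th unbounded face lies to the left of the line directed from $p$ to $q$. We need the following standard facts about this \emph{allowable sequence}. Part~(b) is the separation theorem in the form of Kirchberger.

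\begin{prop}[\cite{GP82,GP84}; see also \cite{OM}]\label{prop:gp}
\leavevmode
\begin{enumerate}[(a)]
\item Each $<_i$ is a linear order and $<_{i+N}$ is its reverse. The relation $p<_iq$ holds for $N$ consecutive indices.
\item Let $A,B\subseteq\cP$ be disjoint. Suppose that no segment spanned by $A$ crosses a segment spanned by $B$, and that no point of either set lies in a triangle spanned by the other. Then all of $A$ precedes all of $B$ in some $<_i$.
\item Let $p_1,\dots,p_4$ be distinct and let $i_1,\dots,i_4$ be cyclically ordered. If $p_j$ is the last of the four points in $<_{i_j}$ for every $j$, then the segments $p_1p_3$ and $p_2p_4$ cross.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:model}
A support model for the disjointness graph of a family $(D_u)_{u\in V}$ of pseudo-disks can be computed in polynomial time.
\end{lem}

\begin{proof}
Assume $|V|\ge2$. Regard the regions as lying on the sphere, and fix a point $o$ outside all of them. From now on $o$ is the point at infinity.

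We build $\cP$ one point at a time. For every $u,v$ with $D_u\cap D_v\neq\emptyset$, including $u=v$, choose a new point $p\in D_u\cap D_v$ that lies on no curve drawn so far. For every earlier point $q$, add a curve through $p$, $q$ and $o$ by Proposition~\ref{prop:sh}. This curve contains no other earlier point $q'$, since it would then share three points with the curve through $q,q',o$. Any two added curves cross at $o$ and at exactly one other point. We obtain a generalized configuration with $O(n^2)$ points.

Each line meets each $D_u$ in a connected set, because it crosses the boundary at most twice and $o\notin D_u$. Hence $D_u$ contains all segments spanned by $\cP_u=\cP\cap D_u$. Being simply connected, it also contains all triangles spanned by $\cP_u$. Let $x_i(p)$ be the rank of $p$ in $<_i$ minus $(|\cP|+1)/2$, and put
\[h_u(i)=\max\{x_i(p):p\in\cP_u\}.\]
Since $x_{i+N}=-x_i$, the inequality $h_u(i)+h_v(i+N)<0$ says that $\cP_u$ precedes $\cP_v$ in $<_i$. This is impossible if $D_u$ meets $D_v$, because then $\cP_u$ meets $\cP_v$. Otherwise it holds for some $i$ by Proposition~\ref{prop:gp}(b). This proves (S1).

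Suppose that (S2) fails, and let $p_j$ be the last point of $\cP_u\cup\cP_v$ in $<_{i_j}$. Then $p_1,p_3\in D_u\setminus D_v$ and $p_2,p_4\in D_v\setminus D_u$. By part~(a), the indices at which a given point is last form a cyclic interval, so the four points are distinct. By part~(c), the segments $p_1p_3$ and $p_2p_4$ cross. The line through $p_2,p_4$ meets $D_u$ in an interval that contains this crossing and contains neither $p_2$ nor $p_4$. This interval lies in the segment $p_2p_4$, and hence in $D_v$. Thus $D_u\setminus D_v$ avoids the line and has points on both of its sides. But the difference of two pseudo-disks is connected, a contradiction.
\end{proof}

\section{From support models to networks on the sphere}\label{sec:network}

In this section $G$ is a nonempty reduced graph with a support model and a fractional perfect matching $c$. By adding the same small positive number to all values, we may assume that no sum $h_u(i)+h_v(i+N)$ is zero.

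\subsection{Sorting the model}

A \emph{list} is a linearly ordered subset of $V$. For a list containing $u$, let $A_u$ be the set consisting of $u$ and the elements before it.

\begin{lem}\label{lem:sort}
In polynomial time we can construct a cylindrical grid, nodes $p_0,\dots,p_{2N-1}$ in this order on its first cycle, and a list at every node, such that the following hold.
\begin{enumerate}[(a)]
\item The list at $p_i$ is $V$, sorted by nondecreasing $h_u(i)$.
\item For every $u\in V$ there is a node $q_u$ that can be reached from every $p_i$ by a walk on which all lists contain $u$ and $A_u$ never gains an element.
\end{enumerate}
\end{lem}

\begin{proof}
At $p_i$, sort $V$ lexicographically by $(h_u(i),h_u(i-1),\dots,h_u(i-2N+1),u)$. By (S2), every pair changes its order at most twice around the cycle. Between consecutive lists insert the intermediate lists of a bubble sort. We get a cycle of polynomial length in which consecutive lists are equal or differ by one adjacent swap, and every pair is swapped at most twice. Repeat a list if necessary to make the length at least four. Label an edge by $g$ if it swaps positions $g$ and $g+1$, and call it \emph{idle} if it changes nothing.

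Each further cycle of the grid is obtained from the previous one by one of three operations. For each operation and each surviving element $u$, we check that from every node of the old cycle we can walk to the new cycle without enlarging $A_u$. This is immediate at nodes whose list is not changed.

\emph{Commuting.} Exchange two consecutive labels that differ by at least two, or of which one is idle. Only the list between them changes. At most one of the two swaps involves $u$, so one of the two neighbouring nodes has the same set $A_u$.

\emph{Flipping.} Replace consecutive labels $g,g-1,g$ by $g-1,g,g-1$. On the three positions concerned, the old lists read $abc$, $acb$, $cab$, $cba$, and only the middle two change. For $u\in\{a,b\}$ walk to $abc$, and for $u=c$ walk to $cba$. For any other $u$, the set $A_u$ is the same in all four lists.

\emph{Deleting.} A \emph{peak} of $v$ consists of a swap that moves $v$ to a later position together with the next swap involving $v$, provided that this one moves it back. Suppose that $v$ has at most one peak. Then around the cycle $A_v$ first grows and then shrinks, so a node where it is smallest can serve as $q_v$. Remove $v$ from all lists. This enlarges no $A_u$.

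All three operations preserve the property that every pair is swapped at most twice. We claim that we can always delete, or flip after some commuting.

Both swaps of a peak have the same label $g$, and no label $g$ or $g+1$ occurs between them. Suppose that $g-1$ occurs $j$ times between them, and let $a_0,\dots,a_j$ be the successive occupants of position $g$. Call the peak \emph{proper} if $a_0\ne a_j$. For $0<i<j$, the stay of $a_i$ at position $g$ is a peak with label $g-1$, and it is proper exactly when $a_{i-1}\neq a_{i+1}$. If none of these peaks is proper, then two elements alternate and are swapped $j$ times, so $j\le2$.

If there is a proper peak, take one with the smallest label $g$. Then $j=1$. All other labels between its two swaps commute with $g$, so we can make $g,g-1,g$ consecutive and flip.

Suppose that there is no proper peak. Then $j\in\{0,2\}$ for every peak. By induction on $g$, the element $a_0$ first moves only to earlier and then only to later positions during a peak. If all edges are idle, any element can be deleted. Otherwise let $g$ be the largest label. Every stay at position $g+1$ is an improper peak, so two elements alternate there, and $g$ occurs exactly twice. Neither element has a peak during the stay of the other. Each therefore has exactly one peak and can be deleted. This proves the claim.

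The sum of the labels is initially at most $n^3$. A flip decreases it by one and the other operations do not increase it. Hence all elements are deleted after polynomially many operations.
\end{proof}

\subsection{The network}

We define a graph $\Pi$ embedded in the sphere and invariant under the antipodal map $x\mapsto-x$. Its vertices are called \emph{nodes}. Place equally spaced nodes $e_0,\dots,e_{2N-1}$ on the equator. Draw the grid of Lemma~\ref{lem:sort} in the northern hemisphere, join each $p_i$ to $e_i$, and add the antipodal copy of this drawing. The literals are as follows.
\begin{itemize}
\item Above a northern node $p$ there is a literal $(p,A)$ for every nonempty prefix $A$ of its list, regarded as a set. Its negation lies above $-p$.
\item Above $e_i$ there is a literal $(e_i,s)$ for every $s$ of the form $h_u(i)$ or $-h_u(i+N)$. Its negation is $(e_{i+N},-s)$.
\end{itemize}
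We add the following arcs of infinite capacity, together with their mirrors.
\begin{itemize}
\item $(p,A)\to(q,B)$, if the northern nodes $p,q$ are equal or adjacent and $A\subseteq B$.
\item $(p_i,A)\to(e_i,s)$, if $h_u(i)\le s$ for all $u\in A$.
\item $(e_i,s)\to(e_i,s')$, if $s<s'$.
\end{itemize}
Put $z_u=(q_u,A_u)$. Every northern literal implied by $z_u$ has $u$ in its set. Together with Lemma~\ref{lem:sort}, this shows that $z_u\preceq(e_i,s)$ if and only if $h_u(i)\le s$. A path of infinite arcs crosses the equator only from north to south, and visits at most one node on it. Hence no literal satisfies $z\preceq\bar z\preceq z$, and by (S1),
\begin{equation}\label{eq:edge}
z_u\preceq\bar z_v\iff uv\in E.
\end{equation}

For every edge $uv$ choose a path $P_{uv}$ of infinite arcs from $z_u$ to $\bar z_v$, with $P_{vu}=\bar P_{uv}$. For every ordered pair $(u,v)$ with $c_{uv}>0$, add the reverse of each arc of $P_{uv}$, with capacity $c_{uv}$. This completes the skew-symmetric network.

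Each arc is \emph{drawn} at a node or on an edge of $\Pi$, and so each walk has a drawing in $\Pi$. Two walks \emph{meet} if their drawings have a common node. We will use the following fact many times.

\begin{observation}\label{obs:chain}
Any two literals above the same node are joined by an infinite arc.
\end{observation}

\begin{lem}\label{lem:cut}
If $X$ is an assignment with $\partial X<\infty$, then $I(X)=\{u:z_u\in X\}$ is independent and $\partial X=n-2|I(X)|$. The minimum of $\partial X$ over all assignments is $\df(G)$.
\end{lem}

\begin{proof}
Independence follows from~\eqref{eq:edge}. The set $X$ contains a suffix of each $P_{uv}$. Hence one reversed arc of $P_{uv}$ leaves $X$ if $u,v\notin I(X)$, and none does otherwise. The edges touching $I(X)$ have $c$-weight $|I(X)|$ out of a total of $n/2$, which gives the formula.

Let $I$ be independent, and let $T$ be the set of literals implied by some $z_u$ with $u\in I$. By~\eqref{eq:edge}, $T\cap\bar T=\emptyset$. Proposition~\ref{prop:2sat}, applied to the infinite arcs, gives an assignment $X_0$ with $\partial X_0<\infty$. Then $X=T\cup(X_0\setminus\bar T)$ is an assignment, no infinite arc leaves it, and $I\subseteq I(X)$.
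\end{proof}

For the analysis we put $k=\df(G)$ and fix an assignment $X$ with $\partial X=k$. The algorithm knows neither. A set of literals is \emph{true} if it is contained in $X$ and \emph{false} if it is disjoint from $X$.

\subsection{Deleting vertices}

The \emph{strength} of a set $S$ of literals is
\[\str(S)=\min\{\partial Y:\ Y\cap S=\emptyset,\ Y\cup\bar Y=L\},\]
where $\min\emptyset=\infty$. When the strength is finite, we fix a minimizer $Y_S$. Strength is monotone under inclusion. It equals the capacity of a minimum cut from $\bar S$ to $S$, so it can be computed in polynomial time. Indeed, every feasible $Y$ is such a cut, and if $Y_0$ is a minimum cut, then so are $Y_0^*$ and the feasible set $Y_0\cup Y_0^*$.

\begin{rrule}\label{rule:del}
Given a set $S$ of literals, delete from $G$ the set $B$ of all vertices $u$ such that $z_u$ implies a literal of $S$.
\end{rrule}

\begin{lem}\label{lem:drop}
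If $S$ is false, then $\alpha(G-B)=\alpha(G)$ and $\df(G-B)\le k-\str(S)$.
\end{lem}

\begin{proof}
The first statement holds because $B\cap I(X)=\emptyset$. Let $y$ be a half-integral optimal solution for $G-B$, extended by zero on $B$. Put $S'=S\cup\{\bar z_v:y_v=1\}$, and let $Y$ be the set of literals that imply no literal of $S'$. No infinite arc leaves $Y$, and $Y\cap S=\emptyset$.

If $z,\bar z\notin Y$, then $\bar s'\preceq s$ for some $s,s'\in S'$. They cannot both lie in $S$, since $S$ is false. By symmetry let $s'=\bar z_v$ with $y_v=1$. Then $v\in B$, or $v$ has a neighbour of value $1$. Both are impossible, so $Y\cup\bar Y=L$.

At most one reversed arc of $P_{uv}$ leaves $Y$. If one does, then $z_u\notin Y$ and $\bar z_v\in Y$, which gives $y_u=0$ and $y_v\le\frac12$. Therefore
\[\str(S)\le\partial Y\le2\sum_{uv\in E}c_{uv}(1-y_u-y_v)=n-2\LP(G-B)=k-\df(G-B).\qedhere\]
\end{proof}

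It remains to find, with constant probability, a false set of strength $\Omega(k)$.

\section{Packing closed walks}\label{sec:wires}

A \emph{wire} is a closed walk $W$ that contains a literal and its negation. We write $[W]$ for the set of literals of $W$ and $\bar W$. A \emph{packing} assigns nonnegative weights to wires so that, for every arc, the weighted number of its traversals by the walks $W$ and $\bar W$ is at most its capacity. Let $\nu$ be the maximum total weight of a packing. It is finite because every wire contains a finite arc. A maximum packing with polynomially many wires of polynomial length can be computed by linear programming: for every $z$, route equal amounts of flow from $z$ to $\bar z$ and back. We fix such a packing.

\begin{lem}\label{lem:meet}
Any two connected subgraphs of $\Pi$ that are invariant under the antipodal map have a common node.
\end{lem}

\begin{proof}
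In the first subgraph take a shortest path that joins two antipodal nodes. Together with its antipode it forms an invariant cycle. The antipodal map exchanges the two sides of this cycle, since otherwise it would have a fixed point by Brouwer's theorem. Hence the second subgraph meets the cycle.
\end{proof}

The next lemma is proved by cutting along random distance thresholds, in the manner of region growing~\cite{GVY96}. Put $\kappa=1200$.

\begin{lem}\label{lem:gap}
We have $k\le\kappa\nu$.
\end{lem}

\begin{proof}
Take an optimal solution of the dual of the packing problem and add its mirror. We get mirror-invariant lengths $\ell\ge0$ that vanish on infinite arcs and give every wire length at least $1$. The sum of capacity times length over the finite arcs is $2\nu$. We destroy all wires by deleting arcs at random. Whenever we delete an arc we also delete its mirror. Thus, if $W$ survives, then $[W]$ is strongly connected by the surviving arcs of $W$ and $\bar W$.

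Let $\lambda(z)$ be the distance from $z$ to $\bar z$. For an arc $z\to z'$ of length $\ell$ we have $\lambda(z)\le\lambda(z')+2\ell$. Choose $\theta\in[\frac14,\frac12)$ uniformly and delete the arcs leaving $\{z:\lambda(z)>\theta\}$. An arc leaves this set with probability at most $8\ell$. Every wire contains a literal with $\lambda\ge\frac12$. Hence every surviving wire lies in
\[M=\{z:\lambda(z)>\theta\text{ and }\lambda(\bar z)>\theta\}.\]

From now on measure distances in the subnetwork induced by $M$. If it has no path from a literal to its negation, no wire is left. Otherwise let $P$ be a shortest such path, and let $\Lambda>\frac14$ be its length. On each of $P$ and $\bar P$, and for $j=0,\dots,8$, mark the first literal whose distance from the start along the path is at least $j\Lambda/8$. Every literal of $P\cup\bar P$ is at distance less than $\Lambda/8$ from one of these at most $18$ marks. Choose $r\in[\Lambda/8,3\Lambda/8]$ uniformly. For every mark, delete the arcs of the subnetwork that leave the out-ball of radius $r$ around it. An arc leaves one of these balls with probability at most $18\cdot16\ell$.

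Suppose that a wire $W$ survives. By Lemma~\ref{lem:meet}, some $a\in P\cup\bar P$ and $b\in[W]$ lie above the same node. After negating both if necessary, $a=b$ or there is an infinite arc $a\to b$. So $b$ lies in the ball around some mark $a'$. Then all of $[W]$ lies in this ball, including $\bar b$. A shortest path from $a'$ to $b$, followed by the mirror of a shortest path from $a'$ to $\bar b$, leads from $a'$ to $\bar a'$ and has length at most $2r<\Lambda$. This contradicts the choice of $P$.

The expected deleted capacity is at most $2(8+288)\cdot2\nu\le\kappa\nu$. By Proposition~\ref{prop:2sat}, some assignment is left only by deleted arcs.
\end{proof}

We say that a wire $W$ \emph{implies} a set $S$ if some literal of $[W]$ implies some literal of $S$.

\begin{lem}\label{lem:weak}
Let $\str(S)<\infty$. The wires $W$ with $[W]\not\subseteq Y_S$ have total weight at most $\str(S)$. They include all wires that imply $S$.
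\end{lem}

\begin{proof}
Both $W$ and $\bar W$ contain a literal of $Y_S$, since $Y_S\cup\bar Y_S=L$. If $[W]\not\subseteq Y_S$, then one of them uses an arc leaving $Y_S$. Finally, a literal that implies a literal of $S$ lies outside $Y_S$.
\end{proof}

\section{Three lemmas on curves}\label{sec:curves}

This section concerns only the embedded graph $\Pi$. All curves run along its edges and may intersect themselves. A \emph{quad} is a closed topological disk whose boundary is divided into a top, a right, a bottom and a left side. A \emph{horizontal crossing} is a curve that joins an inner point of the left side and an inner point of the right side, in either direction, and otherwise lies in the interior. Two disjoint simple horizontal crossings bound a smaller quad, called a \emph{horizontal strip}. They are its \emph{walls}, and its other two sides are its \emph{ends}. Vertical crossings and strips are defined in the same way. Every horizontal crossing meets every vertical one, and it contains a horizontal crossing of every vertical strip.

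\begin{lem}\label{lem:quad}
For every $\delta>0$ there are $\xi,\delta'>0$ with the following property. Let blue and red families of walks in $\Pi$ be given, each of total weight $1$. Suppose that a random blue walk meets a random red walk with probability at least $\delta$, and that every walk meets walks of its own colour of weight at most $\xi$. Then in polynomial time we can find a quad such that blue walks of weight at least $\delta'$ contain horizontal crossings, and red walks of weight at least $\delta'$ contain vertical crossings.
\end{lem}

\begin{proof}
Put $\delta_1=\delta^3/7$, $\delta_2=\delta_1^3/7$, $\xi=\delta_2/3$ and $\delta'=\delta_2/2$. For a walk $\omega$ and disjoint node sets $A,B$, let $\omega[A,B]$ be the part of $\omega$ that ends at its first visit to $B$ and starts at the last visit to $A$ before that, if these visits exist. If $\omega$ visits three disjoint sets, we can name them $A,M,B$ so that $\omega[A,B]$ visits $M$. To see this, let $B$ be the set whose first visit comes last, and let $M$ be the one of the other two that was visited more recently at that moment.

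Choose red walks $r_1,r_2,r_3$ and a blue walk $\beta$ independently. By convexity, $\beta$ meets all three with probability at least $\delta^3$. By symmetry, with probability at least $(\delta^3-3\xi)/6\ge\delta_1$ the red walks are pairwise disjoint and $\beta[r_1,r_3]$ meets $r_2$.

Now take three independent blue walks $\beta_1,\beta_2,\beta_3$. With probability at least $\delta_1^3-3\xi$, the preceding event holds for each of them and they are pairwise disjoint. Let $b_i$ be $\beta_i[r_1,r_3]$ without its first and last node. Then $r_2$ meets all $b_i$. By symmetry again, with probability at least $\delta_2$ we also have that $r_2[b_1,b_3]$ meets $b_2$. Fix $r_1,r_3,\beta_1,\beta_3$ so that the probability over $r_2,\beta_2$ remains at least $\delta_2$. We can try all choices.

Let $K$ be the union of $r_1$, $r_3$, $\beta_1[r_1,r_3]$ and $\beta_3[r_1,r_3]$. It consists of four disjoint connected parts $r_1,b_1,r_3,b_3$, joined cyclically by four edges. For a successful pair $r_2,\beta_2$, the curves $r_2[b_1,b_3]$ and $\beta_2[r_1,r_3]$ lie, apart from their endpoints, in one face of $K$. This face is incident with all four parts.

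The four joining edges lie on a cycle, so each appears at most once on the boundary walk of a face. The boundary walk of a face incident with all four parts therefore passes through them once, in cyclic order, and there are at most two such faces. One of them accounts for probability at least $\delta'$. Shrink it slightly to a closed disk, with its left and right sides along $r_1,r_3$ and its top and bottom along $b_1,b_3$.
\end{proof}

\begin{lem}\label{lem:split}
Let $t\ge1$ be an integer. Suppose that a quad has a family of horizontal crossings of total weight $x$, each of which meets members of weight at most $x/(16t^2)$, itself included. In polynomial time we can find $t$ pairwise disjoint horizontal strips, with walls contained in members of the family, such that for each strip members of weight at least $x/(8t)$ are horizontal crossings of that strip.
\end{lem}

\begin{proof}
Choose a simple crossing inside each member. Order the members by a linear extension of the relation ``is disjoint from and lies above'' on these simple crossings. Since all weights are small, we can form $3t$ consecutive blocks of weight at least $x/(4t)$ each. Greedily choose pairwise disjoint members from the blocks $3i-2$ and $3i$, for $i=1,\dots,t$. This is possible because the earlier choices exclude weight at most $x/(8t)$. Their simple crossings are the walls of the $i$th strip. Every member of block $3i-1$ that avoids both walls lies between them, and these members weigh at least $x/(8t)$.
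\end{proof}

A \emph{cross-cut} of a strip is a simple curve that joins its two walls through its interior. It is \emph{sheltered from} a node set $U$ if no path of $\Pi[U]$ starts at an inner node of the cross-cut, finishes on an end of the strip, and otherwise lies in the interior of the strip.

\begin{lem}\label{lem:shelter}
In a quad, let $H_1,H_2,H_3$ be disjoint horizontal strips and $V_1,V_2,V_3$ disjoint vertical strips. In polynomial time we can list at most $36$ cross-cuts of these strips with the following property. For any two disjoint node sets $U,U'$, a listed cross-cut of some $H_i$ is sheltered from $U$, or a listed cross-cut of some $V_j$ is sheltered from $U'$.
\end{lem}

\begin{proof}
Fix $H=H_i$ and $V=V_j$, and let $r,r'$ be the walls of $V$. Their parts in the interior $H^\circ$ of $H$ are disjoint open arcs that cut $H$ into disks. Both $r$ and $r'$ contain cross-cuts of $H$. In the order of these cross-cuts along $H$, choose two consecutive ones $\rho\subseteq r$ and $\rho'\subseteq r'$. An arc with both endpoints on the same wall of $H$ does not separate them, so they lie on the boundary of one of the disks. Let $F$ be its interior. Since $F$ touches both $r$ and $r'$, it is a component of $H^\circ\cap V^\circ$.

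Each of the two boundary arcs of $F$ between $\rho$ and $\rho'$ contains a subarc that joins $r$ to $r'$ and otherwise avoids them. These subarcs $\tau,\tau'$ lie on walls of $H$ and are cross-cuts of $V$. The cyclic order around $F$ is $\rho,\tau,\rho',\tau'$.

We claim that every curve in $H^\circ$ from $\rho$ to $\rho'$ meets every curve in $V^\circ$ from $\tau$ to $\tau'$. If the first curve leaves the closure of $F$ through one of the open arcs, it returns through the same arc. Replace every such excursion by a part of that arc, and treat the second curve likewise. The new curves lie in the closure of $F$ and have alternating endpoints, so they meet. They still lie in $H^\circ$ and $V^\circ$ respectively, so they meet in $F$, where nothing was added. This proves the claim.

Call $(\rho,\rho')$ a \emph{gate} of $H$ and $(\tau,\tau')$ a gate of $V$. List these four cross-cuts for all nine pairs $i,j$. A gate of $H$ is \emph{closed} if no curve in $\Pi[U]\cap H^\circ$ joins its two cross-cuts. For gates of $V$ use $U'$ instead. By the claim, every pair $i,j$ yields a closed gate. There are only six strips, so one of them has two closed gates. These gates do not interleave, because their disks lie in disjoint strips. The second of their four cross-cuts along the strip is sheltered, since a path from it to either end would pass through a closed gate.
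\end{proof}

\section{Finding a false set of large strength}\label{sec:false}

\begin{theorem}\label{thm:round}
There are absolute constants $\zeta,p_*>0$ and a randomized polynomial time algorithm that, if $\nu>0$, returns with probability at least $p_*$ a false set of strength at least $\zeta\nu$.
\end{theorem}

We first fix the constants. Put $R=4\kappa$ and $\delta=1/(20R^2)$, and take $\xi,\delta'$ from Lemma~\ref{lem:quad}. Put
\[t=\lceil10^7\kappa/\delta'\rceil\qquad\text{and}\qquad w=\frac{\delta'\nu}{2880\,t}.\]
Finally, let $\zeta$ be sufficiently small in terms of $R,\xi,\delta'$ and $t$. In particular we require $2R\zeta\nu\le w/1000$. A set is \emph{strong} if its strength is at least $\zeta\nu$, and \emph{weak} otherwise. It is \emph{mixed} if both it and its mirror are strong.

\subsection{Cutting the wires into pieces}

If some set $\{z\}$ is mixed, return $\{z\}$ or $\{\bar z\}$ at random. This succeeds with probability $\frac12$. Assume from now on that there is no such literal.

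Write each wire as a sequence of literals, and repeatedly cut off the shortest mixed prefix as long as there is one. Call the wire \emph{long} if this yields at least $R$ mixed subwalks, and \emph{short} otherwise. Every change of truth value along $W$ corresponds to an arc of $W$ or $\bar W$ that leaves $X$. Hence
\begin{equation}\label{eq:changes}
\text{the weighted number of changes of truth value along all wires is at most }k.
\end{equation}

Suppose that the long wires weigh at least $\nu/2$. Choose a random long wire and one of its first $R$ mixed subwalks uniformly. By~\eqref{eq:changes}, this subwalk is neither true nor false with probability at most $2k/(R\nu)\le\frac12$. Return it or its mirror at random. This succeeds with probability at least $\frac14$.

We may therefore assume that the short wires weigh at least $\nu/2$. Splitting off the last literal of each mixed subwalk divides a short wire into fewer than $2R$ subwalks, none of which is mixed. Replace each by its mirror if necessary to make it weak. We call the results \emph{blue pieces} and their mirrors \emph{red pieces}. A piece has the weight of its wire, so the blue pieces weigh at most $2R\nu$.

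\begin{lem}\label{lem:grid}
In polynomial time we can find a quad, horizontal crossings contained in distinct blue pieces, and vertical crossings contained in distinct red pieces, such that each family weighs at least $\delta'\nu/3$ and each crossing meets crossings of its own colour of weight at most $\sqrt\zeta\,\nu$.
\end{lem}

\begin{proof}
If two blue pieces meet, then by Observation~\ref{obs:chain} the wire of one implies the other. By Lemma~\ref{lem:weak}, the ordered pairs of blue pieces that meet weigh at most $2\cdot2R\nu\cdot2R\zeta\nu=8R^2\zeta\nu^2$. By Lemma~\ref{lem:meet}, for any two short wires, some blue piece of the first meets a blue or a red piece of the second. So the blue--red pairs that meet weigh at least $(\frac14-8R^2\zeta)\nu^2$.

Discard every blue piece that meets blue weight more than $\sqrt\zeta\,\nu$, together with its mirror. This removes weight at most $8R^2\sqrt\zeta\,\nu$ of each colour. The remaining blue--red pairs that meet weigh at least $(\frac14-8R^2\zeta-32R^3\sqrt\zeta)\nu^2\ge\nu^2/5$. In particular each colour still weighs at least $\nu/3$. After normalizing the weights, Lemma~\ref{lem:quad} applies, because $3\sqrt\zeta\le\xi$.
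\end{proof}

\subsection{Cells, bands and a reference set}

We apply Lemma~\ref{lem:split} several times. Its hypothesis holds each time because $\zeta$ is small. First take $t$ horizontal strips using the blue crossings. In each of them take $t$ vertical strips using the red crossings. This gives $t^2$ pairwise disjoint \emph{cells}, each bounded by a cycle of $\Pi$. Every cell has blue horizontal and red vertical crossings, at most one from each piece, of weight at least $\delta'\nu/(24t)$ in each colour.

In each cell $C$, take $15$ horizontal and $15$ vertical strips. The crossings in one such strip form a \emph{band}. Decrease the weights so that every band weighs exactly $w$. Each crossing is the drawing of a subwalk of a piece. We replace the red subwalks by their mirrors, which are drawn in $-C$, and call all the resulting subwalks \emph{chords}. Thus $C$ owns $15$ bands drawn in $C$ and $15$ bands drawn in $-C$. Every chord lies in a blue piece and is therefore weak. A wire contributes at most $2R$ chords to a band, so Lemma~\ref{lem:weak} gives the following.

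\begin{observation}\label{obs:band}
Let $S$ be weak. In any band, the chords whose wire $W$ satisfies $[W]\not\subseteq Y_S$ weigh at most $w/1000$. The same bound holds for the chords whose wire implies $S$.
\end{observation}

The mirror of every chord $\gamma$ is strong. Indeed, $\gamma$ meets the mirror of every chord in a band of the other direction. By Observation~\ref{obs:chain}, the wire of each of those chords implies $\gamma$ or $\bar\gamma$. By Observation~\ref{obs:band}, these two sets cannot both be weak.

With probability $\frac12$ the algorithm returns the mirror of a random chord. All chords together weigh $30t^2w=O(\nu)$, so this succeeds with constant probability if the true chords weigh at least $\nu$. With the remaining probability the algorithm continues as below, and in the analysis we assume that the true chords weigh less than $\nu$.

For a set $Z$ of literals, let $\wt(Z)$ be the weight of the chords that contain a literal of $Z$. Chords of the same colour come from disjoint parts of the wires. By~\eqref{eq:changes}, we get $\wt(X)\le2k+\nu\le3\kappa\nu$.

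Compute a set $Y_0$ that minimizes $\partial Y_0+\wt(Y_0)+\wt(Y_0^*)$. This is a minimum cut problem with two auxiliary vertices for each chord $\gamma$, since we pay once if $Y_0$ contains a literal of $\gamma$ and once if it omits a literal of $\bar\gamma$. As $X^*=X$, the minimum is at most $7\kappa\nu$. Our reference set is $Y=Y_0\cup Y_0^*$. It satisfies
\[Y\cup\bar Y=L\qquad\text{and}\qquad\partial Y+\wt(Y)\le14\kappa\nu.\]

Let $\partial_C Z$ be the capacity of the arcs that leave $Z$ and are drawn in $C$. Let $\wt_C(Z)$ be the part of $\wt(Z)$ due to chords owned by $C$. The \emph{error} of the cell $C$ is
\[\sum_{Z\in\{X,Y\}}\bigl(\partial_CZ+\partial_{-C}Z+\wt_C(Z)\bigr).\]
The cells are disjoint, so their errors sum to at most $33\kappa\nu$. Some cell therefore has error at most $33\kappa\nu/t^2\le w/100$. The algorithm chooses a cell $C$ uniformly, and we condition on its having this property.

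Divide the $15$ bands of each direction into three \emph{groups} of five consecutive bands. In each of the six groups, the third band is the \emph{core} and the second and fourth are the \emph{buffers}. The algorithm chooses a random chord from the first band and one from the fifth, called the \emph{guards} of the group. A guard $\beta$ is \emph{good} if it is false and $\beta\subseteq Y_\gamma$ for chords $\gamma$ of weight at least $9w/10$ in the adjacent buffer.

The first condition fails with probability at most $1/100$, by the bound on the error. The second fails with probability at most $1/100$, by Observation~\ref{obs:band} and Markov's inequality. Hence all twelve guards are good with probability at least $3/4$. We condition on this as well.

We describe the next computation for a group drawn in $C$. For the other three groups, replace $C$ by $-C$. For each guard $\beta$, compute a maximum flow from the literals of $\beta$ to the core, using only arcs drawn in $C$. Each core chord may absorb, over all its literals, at most its weight. Let $\phi_\beta$ be the value. A minimum cut gives a set $Z_\beta\supseteq\beta$ of literals above $C$ such that
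\begin{equation}\label{eq:guard}
\partial_CZ_\beta+(\text{weight of the core chords containing a literal of }Z_\beta)=\phi_\beta.
\end{equation}

\subsection{The case of a large flow}

If $\phi_\beta\ge w/10$ for some guard $\beta$, the algorithm decomposes that flow into paths and returns a random one.

\begin{lem}\label{lem:large}
The returned path is false and strong with probability at least $4/5$.
\end{lem}

\begin{proof}
A flow path that is not false either ends in a chord that is not false or uses an arc leaving $X$. By the bound on the error, such paths carry at most $w/100$.

The drawing of a flow path stays in the cell, so it meets every chord $\gamma$ of the buffer between $\beta$ and the core. Thus a literal of $\gamma$ implies one of the path, or a literal of the path implies one of $\gamma$. If the path is weak, the first alternative holds for weight at most $w/1000$, by Observation~\ref{obs:band}. Since $\beta$ is good, for chords $\gamma$ of weight at least $w/2$ the path starts in $Y_\gamma$ and contains a literal outside $Y_\gamma$. For a fixed $\gamma$, the paths leaving $Y_\gamma$ carry at most $\partial Y_\gamma<\zeta\nu$. By double counting, the weak paths carry at most $2\zeta\nu\le w/500$. Finally, $w/100+w/500\le\phi_\beta/5$.
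\end{proof}

\subsection{The case of small flows}

Suppose now that $\phi_\beta<w/10$ for all twelve guards. We need one consequence of the optimality of $X$.

\begin{lem}\label{lem:exchange}
Let $Z\supseteq Y$ and $A\subseteq X\setminus Z$. Suppose that no arc, in either direction, joins $A$ to the rest of $X\setminus Z$. Then $e(A,L\setminus(Z\cup A))\le e(Z,A)$.
\end{lem}

\begin{proof}
Put $T=X\setminus A$. The assignment $T\cup\bar A$ is no better than $X=T\cup A$. Expanding both cuts and using skew-symmetry, we get
\[2e(A,\bar T)+e(A,\bar A)\le2e(T,A)+e(\bar A,A).\]
Hence $e(A,\bar T)\le e(T,A)+e(\bar A,A)$. Since $A\cap Y=\emptyset$, we have $\bar A\subseteq Y\subseteq Z$. Together with the hypothesis, this shows that every arc from $A$ to $L\setminus(Z\cup A)$ ends in $\bar T$, and that every arc from $T\cup\bar A$ to $A$ starts in $Z$.
\end{proof}

Let $U$ be the set of nodes above which there is a literal of $X\setminus Y$. Then $U\cap(-U)=\emptyset$. Otherwise there are $z,z'\in X\setminus Y$ such that $z$ and $\bar z'$ lie above the same node. But $\bar z'\in Y\setminus X$, so an infinite arc between them would leave $X$ or $Y$.

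Choose a simple crossing in the drawing of each guard. The two guards of a group then bound a strip, which we call its \emph{row}. The three rows in $C$ are disjoint horizontal strips of $C$. The antipodes of the three rows in $-C$ are disjoint vertical strips of $C$. Apply Lemma~\ref{lem:shelter} with $U'=-U$, and map the vertical strips back to $-C$. We obtain at most $36$ pairs consisting of a row $H$ and a cross-cut $\rho$, and in one of these pairs $\rho$ is sheltered from $U$. The algorithm chooses a pair uniformly. By symmetry, assume that $H\subseteq C$.

Let $\beta,\beta'$ be the guards of $H$, and put $Z=Y\cup Z_\beta\cup Z_{\beta'}$. Let $\Omega$ be the set of literals above interior nodes of $H$. By a minimum cut computation, find the largest set $\hat Z$ that minimizes $\partial_C\hat Z$ subject to $Z\subseteq\hat Z\subseteq Z\cup\Omega$. The algorithm returns
\[S=\{z\notin\hat Z:\ z\text{ lies above an inner node of }\rho\}.\]

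\begin{lem}\label{lem:small}
The set $S$ is strong. If $\rho$ is sheltered from $U$, then $S$ is false.
\end{lem}

\begin{proof}
Consider a core chord that contains a literal of $\hat Z$ but none of $Z$. Its last literal lies above the boundary of $H$, and so outside $\hat Z$. The chord therefore uses an arc leaving $\hat Z$. The chords of a band respect the capacities, so all such chords weigh at most
\[\partial_C\hat Z\le\partial_CZ\le\partial_CY+\partial_CZ_\beta+\partial_CZ_{\beta'}.\]
Add the core chords that contain a literal of $Z$, and use~\eqref{eq:guard} and the bound on the error. We find that the core chords containing a literal of $\hat Z$ weigh at most $w/100+\phi_\beta+\phi_{\beta'}<w/2$. Every other core chord passes above an inner node of $\rho$ and so contains a literal of $S$. By Observation~\ref{obs:band}, $S$ is strong.

Now let $\rho$ be sheltered from $U$. Let $A$ be the union of the components of $X\setminus\hat Z$ that contain a literal of $S$, where the directions of arcs are ignored. No literal of $X\setminus\hat Z$ lies above a wall of $H$. Indeed, above every node of a wall there is a literal $b$ of a guard, and $b\in Z\setminus X$. If $z\in X$ lies above the same node, then the infinite arc between them goes from $b$ to $z$. Since $\partial_CZ<\infty$, we get $z\in Z$.

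All literals of $A$ lie above nodes of $U$. As $\rho$ is sheltered, $A$ cannot reach an end of $H$ either. The boundary of $H$ is a cycle of $\Pi$, so $A\subseteq\Omega$, and all arcs incident with $A$ are drawn in $C$. Lemma~\ref{lem:exchange}, applied to $\hat Z$, now gives $\partial_C(\hat Z\cup A)\le\partial_C\hat Z$. By the maximality of $\hat Z$, the set $A$ is empty. Hence $S$ is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
All steps take polynomial time, and none of them uses $X$. We have seen that the algorithm succeeds with constant probability if there is a mixed literal, if the long wires weigh at least $\nu/2$, or if the true chords weigh at least $\nu$. Otherwise, with probability at least $\frac12\cdot\frac1{t^2}\cdot\frac34$, it continues to a cell of small error and chooses good guards. It then succeeds with probability at least $4/5$ by Lemma~\ref{lem:large}, or at least $1/36$ by Lemmas~\ref{lem:shelter} and~\ref{lem:small}.
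\end{proof}

\section{The algorithm: Proof of Theorems~\ref{thm:main} and~\ref{thm:model}}

A \emph{run} consists of at most $\lceil(\kappa/\zeta)\ln n\rceil+2$ rounds. A round applies Reduction Rule~\ref{rule:nt}, and stops the run if no vertex remains. Otherwise it restricts the support model to the remaining graph, builds the network and computes $\nu$. If $\nu=0$, there is no wire. Proposition~\ref{prop:2sat} then gives an assignment with an empty cut, and Lemma~\ref{lem:cut} gives a maximum independent set of the remaining graph. We add it to the solution and stop. If $\nu>0$, we apply Reduction Rule~\ref{rule:del} to the set returned by Theorem~\ref{thm:round}. Whatever the random choices are, the vertices added to the solution form an independent set.

Conditioned on the earlier rounds, a round finds a strong false set with probability at least $p_*$. When it does, Lemmas~\ref{lem:drop} and~\ref{lem:gap} show that the optimum is preserved and that the deficiency drops from $k$ to at most $(1-\zeta/\kappa)k$. The deficiency is an integer and is initially at most $n$. If all rounds succeed, it therefore reaches zero before the last round. An assignment with an empty cut excludes all wires, so the run then stops with a maximum independent set.

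A run takes polynomial time and succeeds with probability $p_*^{O(\log n)}=n^{-O(1)}$. The best result of polynomially many independent runs is optimal with probability at least $1-2^{-n}$. This proves Theorem~\ref{thm:model}. Combining it with Lemma~\ref{lem:model} proves Theorem~\ref{thm:main}.\qed

\section{Conclusion}

We have shown that a maximum clique in an arrangement of pseudo-disks can be found in randomized polynomial time. Duplicating a vertex in a support model creates a nonadjacent twin, so the result extends to positive integer weights given in unary.

The exponent of our algorithm is very large, and we have made no attempt to reduce it. Randomness is used to sample walks on which the unknown optimal assignment is constant, and we do not know how to avoid this step. Our algorithm also needs the arrangement. For unit disks the graph alone suffices~\cite{RS03}, and it would be interesting to know whether the same is true for pseudo-disks.

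\end{document}
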